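\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[tmargin=1.2in,bmargin=1.2in,lmargin=1.1in,rmargin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\hP}{\hat{\mathbb{P}}}
\newcommand{\hE}{\hat{\mathbb{E}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\C}{\mathcal{C}}

\begin{document}

\title{The dimension drop for random walks on hyperbolic Poisson-Delaunay graphs and percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random walks on Poisson-Delaunay graphs in hyperbolic space, and among independent, possibly vanishing conductances on hyperbolic groups. These walks converge to the boundary. We prove that the law of the limit point has strictly smaller Hausdorff dimension than the part of the boundary reached by the graph. The result holds in every dimension and at every intensity, which settles the singularity conjecture of Benjamini, Paquette and Pfeffer. It also holds for Bernoulli percolation with any $p\in(p_c,1)$ on any Cayley graph of a non-elementary hyperbolic group.
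\end{abstract}

\section{Introduction}\label{sec:intro}

Simple random walk on a leafless Galton-Watson tree $T$ escapes along a random ray. The law $\nu$ of this ray, given $T$, is the harmonic measure. If the offspring number has finite mean and is not constant, a theorem of \cite{LPP95} states that
\begin{align}\label{dropGW}
\dim \nu<\dim \partial T \quad\text{a.s.}
\end{align}
Here $\dim$ denotes Hausdorff dimension, and $\dim\nu$ is the smallest dimension of a set of full measure. The walk is thus confined to an exponentially small part of the tree. This is known as the dimension drop. It has been extended to other walks on random trees, see \cite{Rou18}, by arguments that rest on the recursive structure of the tree.

In this paper we prove \eqref{dropGW} for two standard random graphs with hyperbolic geometry, in which no such recursion is available. The first is the Poisson-Delaunay graph. In the hyperbolic plane, \cite{BPP18} proved that the walk has positive speed and converges to the boundary circle, and conjectured that its harmonic measure is singular. Positive speed in all dimensions is due to \cite{Paq18}. A dimension drop at sufficiently low intensity was obtained by \cite{CLP17}, from asymptotics for the speed. The second model is percolation on a hyperbolic group. There the dimension of the harmonic measure is the ratio of entropy and speed \cite{Sak24} and depends continuously on the parameter \cite{Sak26}, while the dimension of the limit set of a cluster was studied in the planar case by \cite{Lal01}. To our knowledge, the strict inequality was open in both models outside of trees and perturbative regimes. Without disorder, it holds on hyperbolic groups that are not virtually free \cite{GMM18} and fails on regular trees.

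Let us describe the two models. In the first one, $\omega$ is a Poisson process of intensity $\lambda>0$ in the hyperbolic space $\HH^N$, $N\ge2$, of curvature $-1$. Two points $x,y\in\omega$ are neighbors if they lie on the boundary of a closed ball with no point of $\omega$ in its interior. We call such a ball a witness of the edge, and we give every edge the conductance $\xi(x,y)=1$. The boundary of $\HH^N$ is the sphere $S^{N-1}$ with its round metric.

In the second model, $\Gamma$ is a non-elementary hyperbolic group with a finite symmetric generating set. The environment $\omega=(\xi(e))_e$ consists of independent conductances with law $\mu$ on the edges of the Cayley graph. Edges with positive conductance are called open. We assume that for some $\eta>0$
\begin{align}\label{assumption}
\mu(\{0\}\cup[\eta,1])=1,\qquad p:=\mu([\eta,1])>p_c,\qquad \mu\text{ is not a point mass},
\end{align}
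where $p_c$ is the critical value for bond percolation. This covers Bernoulli percolation with $p\in(p_c,1)$, as well as all non-constant uniformly elliptic conductances. The boundary $\partial\Gamma$ carries a visual metric, and the limit set $\Lambda(K)\subset\partial\Gamma$ of an open cluster $K$ is its set of accumulation points.

In both models we write $\PP$ for the law of $\omega$ and put $\pi(x)=\sum_y\xi(x,y)$. The walk $(X_n)$ steps from $x$ to $y$ with probability $\xi(x,y)/\pi(x)$. Started at a vertex $x$ of an infinite cluster, it converges to a boundary point, whose law given $\omega$ we denote by $\nu_x$.

\begin{thm}\label{thm:delaunay}
For every $N\ge 2$ and $\lambda>0$ there is a $c>0$ such that, almost surely,
\begin{align*}
\dim\nu_x\le N-1-c\quad\text{for all vertices $x$ of the Poisson-Delaunay graph.}
\end{align*}
In particular, $\nu_x$ is singular with respect to Lebesgue measure.
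\end{thm}

\begin{thm}\label{thm:perc}
Under \eqref{assumption} there is a $c>0$ such that, almost surely,
\begin{align*}
\dim\nu_x\le\dim\Lambda(K)-c\quad\text{for all infinite clusters $K$ and all $x\in K$.}
\end{align*}
\end{thm}

Theorem \ref{thm:perc} compares $\nu_x$ with the limit set of the cluster itself, which may be much smaller than $\partial\Gamma$. It makes no distinction between the uniqueness and the non-uniqueness phase. The proofs do not give an explicit value for $c$.

Our proof shares some tools with the method by which Glatzel and Nagel \cite{GN20} analyze the speed on Galton-Watson trees with vanishing conductances, building on \cite{LPP95,GMPV12}. They use the invariant measure of the bi-infinite walk, keep only its part on infinite clusters, and measure progress by the horodistance from $X_{-\infty}$. They then replace this boundary point by a position of the walk at a finite time. We work in a similar framework, but we use the horodistance as a clock. This gives a law of large numbers for the environment along the geodesic from $X_0$ to $X_n$. We then show that some local pattern occurs along this geodesic with the wrong frequency. Only an exponentially small fraction of all possible endpoints have this defect, and the dimension drop follows. The counting is in the spirit of pattern theorems \cite{Kes63}. For percolation, the error in the frequency must also have the right sign, so that it cannot be explained by the mere existence of an open path. An explicit formula for the effect of a single conductance provides this sign.

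Section \ref{sec:invariant} introduces the invariant measure and states the law of large numbers. All proofs are in Section \ref{sec:proofs}.

\section{The invariant measure}\label{sec:invariant}

We treat both models together. In the first model, $M=\HH^N$, $\Gamma$ is its isometry group and $o\in M$ is a fixed point. In the second, $M=\Gamma$ with the word metric, $o$ is the identity and $\lambda=1$. The group $\Gamma$ is unimodular. We normalize its Haar measure $\mathrm{d}g$ so that $g\mapsto go$ maps it to the volume on $M$, which is counting measure in the second model.

We write $d$ for the metric of $M$, $|x|=d(o,x)$, and $B(x,r)$ for closed balls. For each $x$ we fix a geodesic $[o,x]$. The Gromov product $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$ satisfies
\begin{align}\label{hyp}
(x|y)_z\ge\min\{(x|w)_z,(w|y)_z\}-\delta
\end{align}
for some $\delta>0$. We omit the base point when it is $o$. The product extends to the compactification $\bar M=M\cup\partial M$, and it equals the distance from $z$ to any geodesic between $x$ and $y$, up to an additive constant. The metric on $\partial M$ is comparable to $e^{-a(\zeta|\zeta')}$ for some $a>0$, with $a=1$ for $\HH^N$. See \cite[Chapter III.H]{BH99} for these facts.

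Let $P_{\omega,x}$ be the law of the bi-infinite walk $X=(X_n)_{n\in\mathbb Z}$ with $X_0=x$, whose past and future are independent copies of the walk from $x$. We write $p_n(x,y)$ for the transition probabilities. By reversibility, the measure
\begin{align*}
Q_\omega=\sum_{x\text{ in an infinite cluster}}\pi(x)P_{\omega,x}
\end{align*}
is invariant under the time shift. Let $\PP^o$ be the law of $\omega\cup\{o\}$ in the first model, and let $\PP^o=\PP$ in the second. With $K_o$ the cluster of $o$, the invariant measure is
\begin{align*}
\hP(\mathrm{d}\omega,\mathrm{d}X)=\gamma^{-1}\pi(o)\one_{\{|K_o|=\infty\}}\,\PP^o(\mathrm{d}\omega)\,P_{\omega,o}(\mathrm{d}X),
\end{align*}
where $\gamma$ makes it a probability measure. Let $F(\omega,X,g)\ge0$ be invariant under the diagonal action of $\Gamma$. Moving $X_0$ to $o$, by the Mecke formula in the first model, and using unimodularity, we get
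\begin{align}\label{transport}
\EE\int F(\omega,X,\mathrm{id})\dd Q_\omega=\lambda\gamma\,\hE\int_\Gamma F(\omega,X,g)\dd g .
\end{align}
In particular, a $\Gamma$-invariant property that holds $\hP$-almost surely holds $Q_\omega$-almost everywhere, for $\PP$-almost every $\omega$.

On $\Gamma$-invariant events, the time shift preserves $\hP$. To see this, apply \eqref{transport} to $f(\omega,X)\one_{\{d(go,X_k)\le1\}}$ for invariant $f$, and use the shift invariance of $Q_\omega$. The shift is also ergodic. Indeed, as for any stationary Markov chain, a shift-invariant event is almost surely determined by $\omega$ and the cluster of $X_0$. In both models $\PP$ is ergodic, and the Delaunay graph is connected. In the second model we also use the indistinguishability theorem \cite[Theorem 3.3 and Remark 3.4]{LS99}: almost surely, no invariant measurable property distinguishes two infinite clusters of Bernoulli percolation, even in the presence of i.i.d.\ labels on the edges.

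The next lemma collects standard consequences. Its proof is in Section \ref{sec:basic}.

\begin{lem}\label{lem:basic}
There are constants $\ell>0$ and $h\ge0$ such that the following hold $\hP$-almost surely.
\begin{itemize}
\item[(i)] $-n^{-1}\log p_n(o,X_n)\to h$ as $n\to\infty$.
\item[(ii)] As $n\to\pm\infty$, $X_n$ converges to distinct points $X_{\pm\infty}\in\partial M$. If $\alpha$ is a unit speed geodesic from $X_{-\infty}$ to $X_{+\infty}$, then $d(X_n,\alpha(\ell n))=o(|n|)$.
\item[(iii)] The measure $\nu_o$ has no atoms, and $\dim\nu_o\le h/(a\ell)$.
\end{itemize}
\end{lem}

In the Cayley graph, $\alpha(t)$ stands for $\alpha(\lfloor t\rfloor)$. For $y,z\in M$ we define the horodistance, and the time at which the walk first passes the level of $z$, by
\begin{align*}
[y-z]=\limsup_{k\to\infty}\big(d(y,X_{-k})-d(z,X_{-k})\big),\qquad
T(z)=\min\{k\in\mathbb Z:[X_k-z]\ge0\}.
\end{align*}
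We check in Section \ref{sec:lln} that $T(z)$ is finite. On the space $\partial^2M$ of pairs of distinct boundary points we then define
\begin{align*}
m_\omega(\,\cdot\,)=Q_\omega\big(T(o)=0,\ (X_{-\infty},X_{+\infty})\in\cdot\,\big).
\end{align*}
This measure counts trajectories modulo time shift according to their endpoints. It is a version of the harmonic geodesic current of \cite{Kai94}, and the underlying measure on trajectories is the one used for random interlacements \cite{Szn10}.

The choice of the time $T(o)$ does not matter. Let $A$ be a shift-invariant set of paths. Let $T,T'$ be integer times that are finite on $A$ and decrease by one when the path is shifted. Then
\begin{align}\label{retime}
Q_\omega(A,\,T=0)=\sum_kQ_\omega(A,\,T=0,\,T'=k)=\sum_kQ_\omega(A,\,T=-k,\,T'=0)=Q_\omega(A,\,T'=0).
\end{align}
In particular, $m_{g\omega}$ is the image of $m_\omega$ under $g\in\Gamma$.

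A test pair consists of continuous functions $\varphi,\psi:\bar M\to[0,1]$ with disjoint supports. By compactness, there is an $R_0$ such that every geodesic from the support of $\varphi$ to the support of $\psi$ meets $B(o,R_0)$. We write $m_\omega(\varphi,\psi)=\int\varphi(\zeta)\psi(\zeta')\dd m_\omega(\zeta,\zeta')$. Given a bounded measurable function $Y$ of the environment, we set
\begin{align}\label{defS}
S(\omega,x)=\int_\Gamma Y(g^{-1}\omega)\,\varphi(g^{-1}o)\,\psi(g^{-1}x)\dd g .
\end{align}
Only those $g$ with $go$ within distance $R_0$ of $[o,x]$ contribute. Thus $S(\omega,x)$ adds up the values of $Y$ along the geodesic $[o,x]$. The following law of large numbers is proved in Section \ref{sec:lln}.

\begin{proposition}\label{prop:lln}
For every test pair, $\EE[m_\omega(\varphi,\psi)]<\infty$. For every bounded measurable $Y$,
\begin{align*}
\lim_{n\to\infty}\frac{S(\omega,X_n)}{n}=\frac1{\lambda\gamma}\,\EE\big[Y(\omega)\,m_\omega(\varphi,\psi)\big]\quad\hP\text{-almost surely.}
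\end{align*}
\end{proposition}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:delaunay}}

The theorem follows once we know that $m_\omega$ is really random.

\begin{lem}\label{lem:random}
In the Poisson-Delaunay model, there is a test pair for which $m_\omega(\varphi,\psi)$ is not almost surely constant.
\end{lem}

Take such a pair and write $m=m_\omega(\varphi,\psi)$. Let $Y_R$ be the conditional expectation of $\operatorname{sign}(m-\EE m)$ given $\omega\cap B(o,R)$, and let $Y=Y_R-\EE Y_R$. By martingale convergence, $\EE[Ym]\to\EE|m-\EE m|>0$ as $R\to\infty$. We fix $R$ so that the limit in Proposition \ref{prop:lln} is positive, and denote this limit by $2\kappa$.

For a deterministic $x$, such a value of $S$ is exponentially unlikely. Cut $[o,x]$ into segments of length at most one, and assign each $g$ in \eqref{defS} to the segment nearest to $go$. Under $\PP$, this writes $S(\omega,x)$ as a sum of at most $|x|+1$ centered, uniformly bounded variables. There is a constant $k$ such that the variables whose indices lie in one residue class modulo $k$ are independent. Adding two points to $\omega$ changes $S$ by a bounded amount. Hoeffding's inequality, applied to each class, gives a $c_1>0$ such that
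\begin{align}\label{ldpoisson}
\PP\big(S(\omega\cup\{o,x\},x)\ge\kappa n\big)\le e^{-c_1n}\qquad\text{for all large $n$ and all }|x|\le2\ell n .
\end{align}

Let $0<\eps<\ell$. The measure $\hP$ is equivalent to $\PP^o\otimes P_{\omega,o}$. By Lemma \ref{lem:basic} and Proposition \ref{prop:lln}, for large $n$ the latter measure gives probability at least $1/2$ to the event
\begin{align*}
\big\{0<|X_n|\le(\ell+\eps)n,\quad p_n(o,X_n)\le e^{-(h-\eps)n},\quad S(\omega,X_n)\ge\kappa n\big\}.
\end{align*}
We sum over the values of $X_n$ and use the Mecke formula and \eqref{ldpoisson}. This yields
\begin{align*}
\frac12\le e^{-(h-\eps)n}\,\lambda\vol B(o,(\ell+\eps)n)\,e^{-c_1n}.
\end{align*}
Since $\vol B(o,r)\le Ce^{(N-1)r}$ and $c_1$ does not depend on $\eps$, we conclude that $h+c_1\le(N-1)\ell$. Lemma \ref{lem:basic}(iii) now gives the theorem with $c=c_1/\ell$. \hfill$\Box$

\subsubsection{Proof of Lemma \ref{lem:random}}

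Suppose that $m_\omega(\varphi,\psi)$ is almost surely constant for every test pair. By Proposition \ref{prop:lln}, $m_\omega$ is almost surely locally finite on $\partial^2M$, and such measures are determined by countably many test pairs. Hence $m_\omega=\bar m$ almost surely, for a deterministic locally finite measure $\bar m$. By equivariance, $\bar m$ is $\Gamma$-invariant. Let $A_z\subset\partial^2M$ be the compact set of pairs whose geodesic meets $B(z,2)$. Then $C_*=\bar m(A_z)$ is finite and does not depend on $z$.

We show that this bounds the effective conductance to infinity,
\begin{align*}
\capa(x)=\pi(x)P_{\omega,x}(X_n\ne x\text{ for all }n\ge1),
\end{align*}
of every vertex $x$. Keep only the trajectories that visit $x$, and use \eqref{retime} with the time of the first visit. Decomposing at the last visit to $x$ shows that a walk conditioned never to return to $x$ still has limit law $\nu_x$. Therefore
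\begin{align}\label{capbound}
m_\omega\ge\capa(x)\,\nu_x\otimes\nu_x .
\end{align}

Since $\nu_x$ has no atoms, it has a conformal barycenter \cite{DE86}. This is a point $z\in\HH^N$ with $\int u(\zeta)\dd\nu_x(\zeta)=0$, where $u(\zeta)$ is the unit tangent vector at $z$ that points to $\zeta$. Under $\nu_x\otimes\nu_x$, the variable $\|u(\zeta)-u(\zeta')\|^2$ has mean $2$ and is at most $4$. It is thus at least $1$ with probability at least $1/3$. In that case $\zeta$ and $\zeta'$ are seen from $z$ at an angle of at least $\pi/3$, and their geodesic passes within distance $\operatorname{arcosh}2<2$ of $z$.

So $\nu_x\otimes\nu_x(A_z)\ge1/3$, and \eqref{capbound} gives $\capa(x)\le3C_*$ for all vertices, almost surely. By the Mecke formula, this contradicts Lemma \ref{lem:hub} below. \hfill$\Box$

\begin{lem}\label{lem:hub}
For every $C<\infty$ we have $\PP^o(\capa(o)>C)>0$.
\end{lem}

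\begin{proof}
For an open half-space $H$, let $D_H$ be the graph formed by the Delaunay edges that have a witness contained in $H$. It depends only on $\omega\cap H$. We first show that $D_H$ has a transient component with positive probability.

Let $\rho_n$ be the largest distance from $X_n$ to a point of its Voronoi cell. All witnesses of edges at $X_n$ lie in $B(X_n,2\rho_n)$. The sequence $(\rho_n)$ is stationary and integrable (see Section \ref{sec:basic}), so $\rho_n=o(n)$. By Lemma \ref{lem:basic}(ii), the union of these balls over $n\ge0$ accumulates at only one boundary point. It is therefore contained in some member of a fixed countable family of half-spaces. Hence there is an $H$ such that, with positive probability, the walk from some vertex $x$ uses only edges of $D_H$. Until it uses another edge, the walk can be coupled with simple random walk on $D_H$. Since it converges to the boundary, the component of $x$ in $D_H$ must be transient.

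Let $z$ be a point of the hyperplane that bounds $H$. Call $(H,z)$ good if $D_H$ has a component $V$ with two properties: $V$ meets $B(z,r_1)$, and every vertex of $V\cap B(z,r_1+1)$ has resistance to infinity at most $r_2$ within $V$. We fix $r_1,r_2$ so that this has positive probability. By invariance, the probability is the same for all pairs $(H,z)$.

Fix $k$ and use the ball model, with $o$ at the origin. Choose disjoint half-spaces $H_1,\dots,H_k$ not containing $o$, of small Euclidean diameter and close to $k$ distinct boundary points. For $w\in H_i$, the hyperbolic ball with diameter $[o,w]$ is the Euclidean ball with the same diameter. If the half-spaces are small enough, this ball misses $H_j$ for all $j\neq i$.

Let $z_i$ be the point of $\overline{H_i}$ nearest to $o$. By independence, all $(H_i,z_i)$ are good with positive probability. On this event, let $V_i$ be corresponding components, and let $w_i$ be the vertex of $V_i$ nearest to $o$. Then $|w_i|\le|z_i|+r_1$. The triangle $o,z_i,w_i$ has an angle of at least $\pi/2$ at $z_i$, so the law of cosines gives
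\begin{align*}
\cosh d(z_i,w_i)\le\frac{\cosh|w_i|}{\cosh|z_i|}\le e^{r_1}.
\end{align*}
Hence $w_i\in B(z_i,r_1+1)$.

Let $R=\max_i|z_i|+r_1$. Delete all points of $\omega\cap B(o,R)$ that lie in no $V_i$, and add the point $o$. The edges of the $V_i$ keep their witnesses. The ball with diameter $[o,w_i]$ has no point in its interior, so $o$ is adjacent to $w_i$. By Rayleigh's principle, $\capa(o)\ge k/(1+r_2)$ in the new configuration.

Finally, if each point in $B(o,R)$ is deleted independently with probability $1/2$, then exactly the required points are deleted with positive probability. The law of the thinned process is equivalent to $\PP$. This gives $\PP^o(\capa(o)\ge k/(1+r_2))>0$ for every $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:perc}}

Since $\mu$ is not a point mass, there is a $t_0$ such that $\chi(e)=\one_{\{\xi(e)>t_0\}}$ has mean $\bar\chi\in(0,1)$. Let $\C_{n,\eps}(x)$ be the increasing event that $o$ and $x$ are joined by an open path that has at most $n$ edges and stays within distance $\eps n$ of $[o,x]$. We need two lemmas. The first says that in certain local situations, the walk prefers directions along which a given edge has small conductance. The second turns a bound on expectations into a bound on the limit set.

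\begin{lem}\label{lem:sign}
There are an edge $e$ at $o$, a test pair, and an event $F$ determined by finitely many conductances other than $\xi(e)$, such that
\begin{align*}
\EE\big[\one_F\,(\bar\chi-\chi(e))\,m_\omega(\varphi,\psi)\big]>0 .
\end{align*}
\end{lem}

\begin{lem}\label{lem:limitset}
Let $h'>0$. Suppose that for every small $\eps>0$ and all large $n$,
\begin{align}\label{manypoints}
\sum_{x:\,||x|-\ell n|\le\eps n}\PP(\C_{n,\eps}(x))\ge e^{(h'-2\eps)n}.
\end{align}
Then almost surely $\dim\Lambda(K)\ge h'/(a\ell)$ for every infinite cluster $K$.
\end{lem}

We apply Proposition \ref{prop:lln} to $Y=\one_F(\bar\chi-\chi(e))$ and denote the positive limit by $2\kappa$. Here
\begin{align*}
S(\omega,x)=\sum_{g\in J_x}w_g\,(\bar\chi-\chi(ge)),\qquad w_g=\one_F(g^{-1}\omega)\,\varphi(g^{-1})\,\psi(g^{-1}x)\in[0,1],
\end{align*}
where $J_x$ is the $R_0$-neighborhood of $[o,x]$. Choose $R$ so that $B(o,R)$ contains $e$ and the edges that determine $F$. Partition $\Gamma$ into finitely many classes $\Gamma_1,\dots,\Gamma_k$, such that distinct points of one class are at distance more than $2R$. Let $S_i$ be the part of the sum with $g\in\Gamma_i$.

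Condition on all conductances except the $\xi(ge)$ with $g\in J_x\cap\Gamma_i$. This fixes the weights in $S_i$. So $S_i$ is a sum of independent centered terms, and it is a decreasing function of the remaining conductances. By the inequalities of Harris and Hoeffding, every increasing event $\C$ satisfies
\begin{align*}
\PP\big(\C\cap\{S_i\ge\kappa n/k\}\big)\le\exp\Big(-\frac{2\kappa^2n^2}{k^2|J_x|}\Big)\PP(\C).
\end{align*}
Since $|J_x|\le C(|x|+1)$, there is a $c_1>0$, independent of $\eps$, such that for $|x|\le2\ell n$
\begin{align}\label{ldperc}
\PP\big(\C_{n,\eps}(x)\cap\{S(\omega,x)\ge\kappa n\}\big)\le ke^{-c_1n}\,\PP(\C_{n,\eps}(x)).
\end{align}

Let $0<\eps<\ell$. By Lemma \ref{lem:basic}(ii) and the thinness of quadrilaterals, $X_0,\dots,X_n$ stay within distance $o(n)$ of $[o,X_n]$. Hence, $\hP$-almost surely, for all large $n$ the point $x=X_n$ has the following properties:
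\begin{align*}
||x|-\ell n|\le\eps n,\qquad \omega\in\C_{n,\eps}(x),\qquad S(\omega,x)\ge\kappa n,\qquad p_n(o,x)\le e^{-(h-\eps)n}.
\end{align*}
Summing over $x$ and using \eqref{ldperc}, we obtain for large $n$
\begin{align*}
\tfrac12\PP(|K_o|=\infty)\le e^{-(h-\eps)n}\,ke^{-c_1n}\sum_{x:\,||x|-\ell n|\le\eps n}\PP(\C_{n,\eps}(x)).
\end{align*}
This implies \eqref{manypoints} with $h'=h+c_1$. By Lemma \ref{lem:limitset} and Lemma \ref{lem:basic}(iii), the theorem holds with $c=c_1/(a\ell)$. \hfill$\Box$

\subsubsection{Proof of Lemma \ref{lem:sign}}

We compute how $m_\omega$ depends on one conductance. Let $e=\{o,s\}$ be an edge, let $W=\{o,s\}$, and let $\omega'$ be the family of conductances other than $\xi(e)$. For $u\in W$ define a measure on $\partial\Gamma$ by
\begin{align*}
q_u(\,\cdot\,)=\sum_{w\notin W}\xi(u,w)\,P_{\omega,w}\big(X_n\notin W\text{ for all }n\ge0,\ X_{+\infty}\in\cdot\,\big),
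\end{align*}
and let $\bar q_u$ be its total mass. Put
\begin{align*}
t=\xi(e)+\sum_{w\notin W}\xi(o,w)\,P_{\omega,w}(\text{the walk hits $W$, and does so first at $s$}).
\end{align*}
By reversibility, $t$ does not change if $o$ and $s$ are exchanged. The measures $q_o,q_s$ and the number $t-\xi(e)$ depend only on $\omega'$. So does the signed measure
\begin{align*}
\sigma=\bar q_s\,q_o-\bar q_o\,q_s .
\end{align*}
It has total mass zero. By Lemma \ref{lem:basic}(iii), it almost surely has no atoms.

Suppose that $\Delta=t(\bar q_o+\bar q_s)+\bar q_o\bar q_s$ is positive. This is the case if $e$ is an open edge of an infinite cluster. It is also the case if $\sigma\neq0$, since then $\bar q_o,\bar q_s>0$. Watch the walk only while it is in $W$. From $u$, it moves to the other vertex with probability $t/\pi(u)$, is killed with probability $\bar q_u/\pi(u)$, and otherwise stays at $u$. Thus the matrix $G(u,w)=\pi(w)^{-1}\sum_{n\geq 0}p_n(u,w)$ on $W\times W$ is
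\begin{align*}
G=\begin{pmatrix}t+\bar q_o&-t\\-t&t+\bar q_s\end{pmatrix}^{-1}
=\frac1\Delta\begin{pmatrix}t+\bar q_s&t\\t&t+\bar q_o\end{pmatrix}.
\end{align*}
Decomposing at the last visit to $W$ gives $\nu_u=\sum_wG(u,w)q_w$, and hence
\begin{align}\label{gradient}
\nu_o-\nu_s=\sigma/\Delta .
\end{align}

Next we split $m_\omega$ according to whether the trajectory visits $W$. In the definition of $m_\omega$ we may let the walk start at any vertex with $\pi(x)>0$, since walks in finite clusters do not converge to the boundary. The contribution $m'$ of the trajectories that avoid $W$ therefore depends only on $\omega'$. For the other trajectories we use \eqref{retime} with the time of the first visit to $W$. Their contribution is $\sum_uq_u\otimes\nu_u$. So almost surely on $\{\sigma\ne0\}$,
\begin{align}\label{splitm}
m_\omega(\varphi,\psi)=m'(\varphi,\psi)+\sum_{u,w\in W}q_u(\varphi)\,G(u,w)\,q_w(\psi).
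\end{align}
On the right hand side, $\xi(e)$ enters only through $t$. With $v=(1,-1)^{\top}$ we have $\partial_tG=-Gvv^{\top}G$. By \eqref{gradient}, the derivative of the right hand side in $t$ is therefore
\begin{align}\label{derivative}
-\sigma(\varphi)\,\sigma(\psi)/\Delta^2 .
\end{align}

We claim that $\PP(\sigma\neq0)>0$ for some edge $e$ at $o$. Otherwise, by \eqref{gradient} and invariance, $x\mapsto\nu_x$ is almost surely constant on each infinite cluster. For every Borel set $A$, the martingale $\nu_{X_n}(A)$ converges to $\one_A(X_{+\infty})$. So $\nu_o$ would take only the values $0$ and $1$, and would be a point mass. This contradicts Lemma \ref{lem:basic}(iii).

If $\sigma\neq0$, its positive part is non-zero and has no atoms. Hence there are two disjoint compact sets of positive $\sigma$-measure. Approximating their indicator functions, we find a test pair with $\sigma(\varphi)>0$ and $\sigma(\psi)>0$. These conditions are open in the supremum norm, and the set of test pairs is separable. There is thus a deterministic test pair for which
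\begin{align*}
F^*=\{\sigma(\varphi)>0,\ \sigma(\psi)>0\}
\end{align*}
has positive probability.

The event $F^*$ depends only on $\omega'$. On $F^*$, \eqref{splitm} is a strictly decreasing function of $\xi(e)$, by \eqref{derivative}. It is therefore strictly negatively correlated with $\chi(e)$ given $\omega'$, and
\begin{align*}
\EE\big[\one_{F^*}(\bar\chi-\chi(e))\,m_\omega(\varphi,\psi)\big]>0.
\end{align*}
Since $m_\omega(\varphi,\psi)$ is integrable, this inequality persists if $F^*$ is replaced by a close enough event $F$ that depends on finitely many coordinates of $\omega'$. \hfill$\Box$

\subsubsection{Proof of Lemma \ref{lem:limitset}}

We embed a Galton-Watson tree in $K_o$ by a ping-pong construction; compare \cite{Lal01}. Fix a small $\eps<\ell/100$, let $n$ be large, and put $r=\eps n$ and $L=\ell n$. The constants $C_0,C_1,C_2$ below depend only on the Cayley graph.

Since $\Gamma$ is non-elementary, it contains three elements $g_1,g_2,g_3$ of infinite order whose six fixed points in $\partial\Gamma$ are distinct. Choose positive powers $b_i$ of $g_i$ with $10r\le|b_i|\le11r$. Then $(b_i|b_j)\le C_0$ and $(b_i^{-1}|b_j^{-1})\le C_0$ for $i\neq j$. Put $C_1=C_0+\delta$ and $C_2=C_1+\delta$. By \eqref{hyp}, for each $x$ there is at most one $i$ with $(x^{-1}|b_i)>C_1$, and at most one $i$ with $(b_i^{-1}|x)>C_1$. Hence, for some $b\in\{b_1,b_2,b_3\}$, a third of the sum in \eqref{manypoints} comes from points with
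\begin{align}\label{aligned}
(x^{-1}|b)\le C_1,\qquad(b^{-1}|x)\le C_1 .
\end{align}
Losing a further factor $|B(o,20r)|$, we keep only a set $D$ of such points with mutual distances larger than $20r$. Then $(x|x')\le L-9r$ for distinct $x,x'\in D$. Define
\begin{align*}
U=\{y:(b^{-1}|y)\le C_2\},\qquad U_x=\{y:(o|y)_x\le C_2\}\quad(x\in D).
\end{align*}
Every $y\in U_x$ satisfies $|y|\ge(x|y)\ge L-r-C_2$. For large $n$, these sets have the following properties.

\begin{itemize}
\item[(a)] \emph{We have $[o,x]\subset U$, $x[o,b]\subset U_x$ and $U_x\subset U$.} The first two inclusions follow from \eqref{aligned}, since the Gromov product is monotone along geodesics from the base point. If $y\in U_x$, then $(x|y)>C_2$. So \eqref{hyp} and \eqref{aligned} force $(b^{-1}|y)\le C_2$.

\item[(b)] \emph{If $y\in U$, then $xby\in U_x$ and $|xby|\ge|x|+|b|+|y|-4C_2$.} Indeed, $|by|\ge|b|+|y|-2C_2$ and $(b|by)=|b|-(b^{-1}|y)>C_2$. So \eqref{hyp} and \eqref{aligned} force $(x^{-1}|by)\le C_2$, which gives both claims.

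\item[(c)] \emph{If $x\ne x'$, $y\in U_x$ and $y'\in U_{x'}$, then $(y|y')\le L-9r+2\delta$ and $d(y,y')\ge15r$.} For the first bound, apply \eqref{hyp} twice along $x,y,y',x'$. The second follows from the first and from the lower bound on $|y|$ and $|y'|$.
\end{itemize}

For a word $u=(x_1,\dots,x_k)$ with letters in $D$, let $z_u=x_1b\cdots x_kb$. By (a) and (b),
\begin{align}\label{nested}
z_{ux}U\subset z_uU_x\subset z_uU .
\end{align}
We attach two subsets of $z_uU$ to $u$:
\begin{align*}
A_u=\bigcup_{x\in D}z_u[o,x],\qquad A'_u=\bigcup_{x\in D}z_ux[o,b].
\end{align*}
We claim that $d(A_u,A_w)\ge7r$ and $A'_u\cap A'_w=\emptyset$ whenever $u\neq w$. If neither word extends the other, this follows from \eqref{nested} and (c). Otherwise we may assume, by translation, that $u$ is empty and that $w$ begins with $x$. Then $A_u\subset B(o,L+r)$, while $A_w\subset xbU$ lies outside $B(o,L+8r)$ by (b). Likewise $A'_u\subset B(o,L+12r)$, while $A'_w\subset\bigcup_{x'}xbU_{x'}$ lies outside $B(o,2L)$ by (b). This proves the claim.

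Write the set of open edges as the union of two independent percolations $\omega_1$ and $\omega_2$, with parameters $(1-\eps)p$ and $p_2\ge\eps p$. Declare $ux$ a child of $u$ if the translate of $\C_{n,\eps}(x)$ by $z_u$ occurs in $\omega_1$ and the path $z_ux[o,b]$ is open in $\omega_2$. By the claim, the sets of children of different words are independent and identically distributed. The descendants of the empty word thus form a Galton-Watson tree $\mathcal T$ with bounded offspring, and $z_u\in K_o$ for all $u\in\mathcal T$.

A path with at most $n$ edges survives the thinning from $p$ to $(1-\eps)p$ with probability at least $(1-\eps)^n$. So the offspring mean of $\mathcal T$ is at least
\begin{align*}
\frac{(1-\eps)^n(\eps p)^{11r}}{3\,|B(o,20r)|}\,e^{(h'-2\eps)n}\ge e^{(h'-\eps')n},
\end{align*}
where $\eps'$ depends only on $\eps$, $p$ and the graph, and $\eps'\to0$ as $\eps\to0$. Let two rays of $\mathcal T$ be at distance $e^{-k}$ if they share exactly $k$ letters. For small $\eps$, the tree survives with positive probability. On survival, the dimension of $\partial\mathcal T$ is the logarithm of the offspring mean \cite{Haw81}.

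The points $z_u$ along a ray are distinct. We assign to each ray one of their accumulation points, which lies in $\Lambda(K_o)$. Suppose that two rays share exactly the word $u$, of length $k$. By \eqref{nested} and (c), the Gromov product of the assigned points is at most $|z_u|+L\le k(L+12r)+L$. So the assignment is injective, and its inverse is H\"older continuous with exponent $1/(a(L+12r))$. Hence, with positive probability,
\begin{align*}
\dim\Lambda(K_o)\ge\frac{h'-\eps'}{a(\ell+12\eps)}.
\end{align*}
By indistinguishability and ergodicity, this bound holds almost surely for all infinite clusters. It remains to let $\eps\to0$. \hfill$\Box$

\subsection{Proof of Lemma \ref{lem:basic}}\label{sec:basic}

We begin with integrability in the Delaunay model. Let $\rho_0$ be the largest distance from $o$ to a point of its Voronoi cell. If $\rho_0\ge r$, then some open ball of radius $r$ with center at distance $r$ from $o$ is empty. Covering this sphere of centers by unit balls gives
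\begin{align*}
\PP^o(\rho_0\ge r)\le Ce^{Nr}\exp\big(-\lambda\vol B(o,r-1)\big).
\end{align*}
All neighbors of $o$ lie in $B(o,2\rho_0)$. So $\rho_0$ and $\pi(o)$ have all moments, and $|X_1|$ and $\log p_1(o,X_1)$ are $\hP$-integrable. In the second model these two variables are bounded. In both models, Kingman's theorem gives (i), as well as $|X_n|/n\to\ell$ for a constant $\ell$.

In the Delaunay model, simple random walk has positive speed in the metric of $\HH^N$ by \cite{Paq18}, that is, $\ell>0$. In the second model, all infinite clusters have anchored expansion \cite{HH21}. On a graph of bounded degree with anchored expansion and uniformly elliptic conductances, the walk has positive lower speed in the graph metric \cite{Vir00}. The Varopoulos-Carne bound \cite[Chapter 13]{LP16} then gives $h>0$. Balls in $\Gamma$ grow at most exponentially, so (i) implies $h\le C\ell$, and again $\ell>0$.

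By stationarity, $d(X_n,X_{n+1})=o(|n|)$. In a hyperbolic space, a sequence with this property and with $|X_n|/n\to\ell>0$ stays within distance $o(n)$ of $\alpha_+(\ell n)$, for some geodesic ray $\alpha_+$ \cite[Theorem 7.2]{Kai00}. The past of the walk follows a ray $\alpha_-$ in the same way. On the event that the two rays have the same endpoint, they stay at bounded distance, so that $d(X_{-n},X_n)=o(n)$. But $d(X_{-n},X_n)/n\to2\ell$ in probability, by stationarity. So this event has probability zero. The two halves of $\alpha$ are at bounded distance from $\alpha_\pm$, and (ii) follows.

Given $\omega$, the points $X_{\pm\infty}$ are independent with law $\nu_o$. Since they are distinct, $\nu_o$ has no atoms. Finally, let $E_n$ be the union of the sets
\begin{align*}
\{\zeta\in\partial M:(x|\zeta)\ge(\ell-\eps)n\}
\end{align*}
over all $x$ with $p_n(o,x)\ge e^{-(h+\eps)n}$. There are at most $e^{(h+\eps)n}$ such sets, and each has diameter at most $Ce^{-a(\ell-\eps)n}$. So $\limsup_nE_n$ has dimension at most $(h+\eps)/(a(\ell-\eps))$. By (i) and (ii), it has full $\nu_o$-measure. Letting $\eps\to0$ gives (iii). \hfill$\Box$

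\subsection{Proof of Proposition \ref{prop:lln}}\label{sec:lln}

Below, $C$ and $O(1)$ depend only on $M$, the test pair and $\sup|Y|$, while the $o(\cdot)$ terms may be random. Let $\alpha$ be as in Lemma \ref{lem:basic}(ii). Since $X_{-k}\to X_{-\infty}$, \eqref{hyp} shows that $(\alpha(s)|X_{-k})_{\alpha(t)}\le\delta$ for $s\ge t$ and all large $k$. Hence, for any $s,t$,
\begin{align}\label{horo}
d(\alpha(s),X_{-k})-d(\alpha(t),X_{-k})=s-t+O(1)\quad\text{for all large }k .
\end{align}
The horodistance is $1$-Lipschitz in both arguments, so
\begin{align*}
\big|[X_k-z]-(\ell k-t)\big|\le d(z,\alpha(t))+O(1)+o(|k|),
\end{align*}
where the last term depends neither on $z$ nor on $t$. This shows that $T(z)$ is finite for every $z$. It also shows that, for $z$ within a fixed distance of $\alpha(t)$,
\begin{align}\label{clock}
T(z)=t/\ell+o(|t|)\quad\text{as }|t|\to\infty .
\end{align}

Define
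\begin{align*}
f(g)=Y(g^{-1}\omega)\,\varphi(g^{-1}X_{-\infty})\,\psi(g^{-1}X_{+\infty}),\qquad Z_k=\int_\Gamma\one_{\{T(go)=k\}}f(g)\dd g .
\end{align*}
The variables $Z_k$ are $\Gamma$-invariant and form a stationary ergodic sequence. The function $f$ vanishes unless $go$ is within distance $R_0$ of $\alpha$.

Suppose that $z$ and $z'$ are within distance $R_0$ of $\alpha(t)$ and $\alpha(t')$, and that $T(z)=T(z')=0$. Then $[X_0-z]\ge0$ and $[X_0-z']<d(X_{-1},X_0)$. By \eqref{horo}, this gives $t-t'\le d(X_{-1},X_0)+O(1)$. Consequently,
\begin{align*}
\int_\Gamma\one_{\{T(go)=0\}}|f(g)|\dd g\le C\big(1+d(X_{-1},X_0)\big),
\end{align*}
which is $\hP$-integrable. Formula \eqref{transport} now yields
\begin{align*}
\lambda\gamma\,\hE[Z_0]=\EE\big[Y(\omega)\,m_\omega(\varphi,\psi)\big].
\end{align*}
For $Y=1$ this is the first assertion. By the ergodic theorem, the second assertion follows once we show that
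\begin{align}\label{compare}
S(\omega,X_n)-\sum_{k=1}^nZ_k=o(n)\quad\text{almost surely.}
\end{align}

Fix $0<\eps<\ell/4$ and a large constant $R_1\ge R_0$. Let $I_n$ be the set of $g$ for which $go$ is within distance $R_1$ of $\alpha([\eps n,(\ell-\eps)n])$. Its Haar measure is at most $C\ell n$. By \eqref{clock}, for large $n$ every $g\in I_n$ satisfies $1\le T(go)\le n$. Conversely, if $f(g)\ne0$ and $1\le T(go)\le n$, then $go$ is within distance $R_0$ of $\alpha([-\eps n,(\ell+\eps)n])$. Therefore, for large $n$,
\begin{align}\label{compare1}
\Big|\sum_{k=1}^nZ_k-\int_{I_n}f(g)\dd g\Big|\le C\eps n .
\end{align}

The endpoints of $[o,X_n]$ are within distance $o(n)$ of $\alpha(0)$ and $\alpha(\ell n)$. By the thinness of quadrilaterals, all points of $[o,X_n]$ at distance more than $2\eps n$ from both ends are within distance $O(1)$ of $\alpha([\eps n,(\ell-\eps)n])$. If $R_1$ is large enough, the complement of $I_n$ thus contributes at most $C\eps n$ to $S(\omega,X_n)$.

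For $g\in I_n$, both $(o|X_{-\infty})_{go}$ and $(X_n|X_{+\infty})_{go}$ are at least $\eps n-o(n)$. Since $\varphi$ and $\psi$ are uniformly continuous on $\bar M$, it follows that
\begin{align*}
\sup_{g\in I_n}\big|\varphi(g^{-1}o)\psi(g^{-1}X_n)-\varphi(g^{-1}X_{-\infty})\psi(g^{-1}X_{+\infty})\big|\longrightarrow0 .
\end{align*}
So $S(\omega,X_n)$ differs from $\int_{I_n}f(g)\dd g$ by at most $C\eps n+o(n)$. Together with \eqref{compare1}, and since $\eps$ is arbitrary, this proves \eqref{compare}. \hfill$\Box$

\begin{thebibliography}{GMPV12}
\small

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BPP18]{BPP18} I.~Benjamini, E.~Paquette and J.~Pfeffer. Anchored expansion, speed and the Poisson-Voronoi tessellation in symmetric spaces. \emph{Ann. Probab.} 46, 2018.

\bibitem[CLP17]{CLP17} M.~Carrasco, P.~Lessa and E.~Paquette. A Furstenberg type formula for the speed of distance stationary sequences. arXiv preprint, 2017.

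\bibitem[DE86]{DE86} A.~Douady and C.~Earle. Conformally natural extension of homeomorphisms of the circle. \emph{Acta Math.} 157, 1986.

\bibitem[GMM18]{GMM18} S.~Gou\"ezel, F.~Math\'eus and F.~Maucourant. Entropy and drift in word hyperbolic groups. \emph{Invent. Math.} 211, 2018.

\bibitem[GMPV12]{GMPV12} N.~Gantert, S.~M\"uller, S.~Popov and M.~Vachkovskaia. Random walks on Galton-Watson trees with random conductances. \emph{Stochastic Process. Appl.} 122, 2012.

\bibitem[GN20]{GN20} T.~Glatzel and J.~Nagel. The speed of random walk on Galton-Watson trees with vanishing conductances. arXiv preprint, 2020.

\bibitem[Haw81]{Haw81} J.~Hawkes. Trees generated by a simple branching process. \emph{J. London Math. Soc.} 24, 1981.

\bibitem[HH21]{HH21} J.~Hermon and T.~Hutchcroft. Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution. \emph{Invent. Math.} 224, 2021.

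\bibitem[Kai94]{Kai94} V.~Kaimanovich. Ergodicity of harmonic invariant measures for the geodesic flow on hyperbolic spaces. \emph{J. Reine Angew. Math.} 455, 1994.

\bibitem[Kai00]{Kai00} V.~Kaimanovich. The Poisson formula for groups with hyperbolic properties. \emph{Ann. of Math.} 152, 2000.

\bibitem[Kes63]{Kes63} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4, 1963.

\bibitem[Lal01]{Lal01} S.~Lalley. Percolation clusters in hyperbolic tessellations. \emph{Geom. Funct. Anal.} 11, 2001.

\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres. \emph{Probability on trees and networks}. Cambridge University Press, 2016.

\bibitem[LPP95]{LPP95} R.~Lyons, R.~Pemantle and Y.~Peres. Ergodic theory on Galton-Watson trees: speed of random walk and dimension of harmonic measure. \emph{Ergodic Theory Dynam. Systems} 15, 1995.

\bibitem[LS99]{LS99} R.~Lyons and O.~Schramm. Indistinguishability of percolation clusters. \emph{Ann. Probab.} 27, 1999.

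\bibitem[Paq18]{Paq18} E.~Paquette. Distributional lattices on Riemannian symmetric spaces. In \emph{Unimodularity in randomly generated graphs}, Contemp. Math. 719, 2018.

\bibitem[Rou18]{Rou18} P.~Rousselin. Invariant measures, Hausdorff dimension and dimension drop of some harmonic measures on Galton-Watson trees. \emph{Electron. J. Probab.} 23, 2018.

\bibitem[Sak24]{Sak24} K.~Sakamoto. Harmonic measures in percolation clusters on hyperbolic groups. arXiv preprint.

\bibitem[Sak26]{Sak26} K.~Sakamoto. Continuity for random walks in hyperbolic percolation: drift, entropy, and dimension. arXiv:2609.08519, 2026.

\bibitem[Szn10]{Szn10} A.-S.~Sznitman. Vacant set of random interlacements and percolation. \emph{Ann. of Math.} 171, 2010.

\bibitem[Vir00]{Vir00} B.~Vir\'ag. Anchored expansion and random walk. \emph{Geom. Funct. Anal.} 10, 2000.

\end{thebibliography}

\end{document}
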